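# Treewidth, Rounding, and Exact FPT Algorithms for Parity, Mean-Payoff and Stochastic Games

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a turn-based stochastic game, two players and chance move a token along the arcs of a digraph, and the task is to compute values and optimal strategies. Parity, mean-payoff, discounted and simple stochastic games are all of this kind. We study them with respect to the treewidth $\mathrm{tw}$ and the clique-width $\mathrm{cw}$ of the graph. For inputs of $N$ bits, with all numbers in binary, we show the following:

- All these games can be solved in time $N^{O(\mathrm{tw})}$. For mean-payoff and stochastic games of bounded treewidth, this replaces a quasi-polynomial bound by a polynomial one.
- All these games can be solved in time $2^{O(\mathrm{tw}^2\log \mathrm{tw})}N^{O(1)}$. In particular, parity games are fixed-parameter tractable by treewidth alone.
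- Parity games, and mean-payoff games with rewards on vertices, can be decided in time $2^{O(\mathrm{cw}^2\log \mathrm{cw})}N^{O(1)}$, given a clique-width expression.

The algorithms are deterministic and exact, although they are based on a rounding technique designed for approximating $(k,r)$-Center.

## 1 Introduction

This paper is about infinite games on a finite digraph whose vertices belong to two players, Max and Min, or to chance. The owner of the current vertex chooses the next arc. Max tries to maximize, and Min to minimize, a payoff determined by the resulting walk. Different payoffs give parity games, mean-payoff games [EM79, ZP96], discounted games [Sha53] and simple stochastic games [Con92]. These problems are central to verification and to sequential decision making. They lie in NP ∩ coNP, and their complexity has been a prominent question for decades.

It is natural to ask what happens when the graph has small treewidth. Obdržálek [Obd03] showed that parity games are then solvable in polynomial time. In his algorithm and in its improvement [FS13], the degree of the polynomial grows with the treewidth, and the existence of an FPT algorithm has remained open (see [GLMMO15]). For games with numerical payoffs, even polynomial time has been out of reach. The best treewidth-based bound we know is the quasi-polynomial $N^{O(\mathrm{tw}\log n)}$ of Chatterjee, Meggendorfer, Saona and Svoboda [CMSS23], where $n$ is the number of vertices. We settle both questions:

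- *Parity, mean-payoff, discounted, simple stochastic and stochastic mean-payoff games can be solved in time $N^{O(\mathrm{tw})}$ (Theorem 7).*

  The algorithm runs a dynamic program over rounded labels polynomially many times, and refines the rounding after each run.

- *The same games can be solved in time $2^{O(\mathrm{tw}^2\log \mathrm{tw})}N^{O(1)}$ (Theorem 13).*

  This is the main result. The bound is polynomial up to treewidth $O(\sqrt{\log N/\log\log N})$, so it would not follow from a quasi-polynomial algorithm for general graphs. The proof uses only monotonicity and invariance under adding constants, and it extends to approximating concurrent discounted games (Corollary 14).

- *The winner of a parity game, or of a mean-payoff game with rewards on vertices, can be found in time $2^{O(\mathrm{cw}^2\log \mathrm{cw})}N^{O(1)}$, given a clique-width expression (Theorem 15).*

  For parity games this improves the XP algorithm of [Obd07]. Some restriction on the rewards is needed: with arbitrary arc rewards, bounded clique-width is as hard as the general case [CHKN14].

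Our starting point is the FPT approximation scheme for $(k,r)$-Center of Katsikarelis, Lampis and Paschos [KLP17], which builds on [Lam14]. That scheme restates its problem as a search for distance labels obeying local inequalities. It rounds the labels to polylogarithmically many values, and it balances the decomposition so that the cost of rounding accumulates over few levels.

The values of a game are labels of the same kind. Rounding them to powers of $1+\delta$ does not work, because rewards have both signs and an exponentially small quantity may decide the winner. We therefore round *differences* of labels, and we *learn* the rounding grid instead of fixing it. We show that a rounded computation can go wrong in only one way: one of the few intervals it used contains the corresponding difference of a fixed, unknown certificate. We cannot tell which interval this is, so we halve all of them. This can be necessary only polynomially often.

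**Related Work:** Parity games are solvable in quasi-polynomial time and are FPT by the number of priorities [CJKLS17]. Simple stochastic games are polynomial-time solvable for bounded feedback vertex set [ACS14]. Viewing games as systems of monotone inequalities is standard [AGG12, BM18], and the sectors of Lemma 3 come from tropical convexity [DS04]. Our outer loop resembles counterexample-guided abstraction refinement [CGJLV00].

Lemma 8 is the tropical centerpoint theorem [GM10], proved through the linear program of [CJ24]. Chen, Li and Yannakakis [CLY24] used similarly balanced points to find fixed points of $\ell_\infty$-contractions with polynomially many queries. Their number of queries grows with the number of bits of precision, which would be too expensive inside a recursion. Our grid removes this dependence. Finally, Section 6 adapts the biclique elimination of [KLP17], which goes back to [GW00].

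## 2 Definitions and Preliminaries

A *game* is a digraph $G=(V,E)$ without parallel arcs in which every vertex has an outgoing arc. Each vertex belongs to Max, belongs to Min, or is *random*. Each arc has a rational reward $r(u,v)$. The arcs leaving a random vertex also have positive rational probabilities summing to 1. A play collecting rewards $r_0,r_1,\dots$ has *discounted payoff* $\sum_i\beta^ir_i$, for a rational $\beta\in(0,1)$ in the input, and *mean payoff* $\liminf_j \frac1j\sum_{i<j}r_i$. The players optimize the expected payoff.

A *mean-payoff game* has no random vertices, while a *stochastic mean-payoff game* may have them. A *simple stochastic game* is the special case of the latter in which the only nonzero reward is 1, on the loop of an absorbing target. A *parity game* has no random vertices and has an integer priority on each vertex. Max wins it if the largest priority seen infinitely often is even. To *solve* a game is to compute the value (or winner) of every vertex, together with optimal positional strategies.

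Write $\mathrm{op}_u$ for the maximum, minimum or expectation over the arcs leaving $u$, according to the owner of $u$. The *Bellman operator* of a discounted game is
$$F_u(x)=\mathrm{op}_u\big(r(u,v)+\beta x(v)\big).$$
It is monotone, and $F(x+c)=F(x)+\beta c$ for every constant $c$.

**Theorem 1.** *The following are known.*

*(a) [Sha53] The value vector $\mathrm{val}$ of a discounted game is the unique fixed point of $F$. Positional strategies that attain the maxima and minima in $F(\mathrm{val})$ are optimal.*

*(b) [AM09] Given a stochastic mean-payoff game, one can compute in polynomial time a $\beta$ such that optimal positional strategies for discount $\beta$ are optimal for the mean payoff.*

*(c) [Jur98] In a parity game with $n\ge2$ vertices and priorities in $\{0,\dots,2n\}$, give reward $(-n)^p$ to the arcs leaving a vertex of priority $p$. Max wins from exactly the vertices of nonnegative mean-payoff value, and optimal positional strategies are winning on the respective regions.*

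Priorities can always be renumbered as in (c), and these reductions keep the graph. Since $\mathrm{val}$ solves the linear system given by a pair of optimal strategies, its entries have denominators $2^{N^{O(1)}}$. They can be recovered by continued fractions from approximations with polynomially many bits. Hence, to solve any of our games, it suffices to approximate $\mathrm{val}(s)$ within $2^{-j}$, for a given vertex $s$ of a discounted game and a polynomially bounded $j$.

The treewidth of a digraph is that of its underlying undirected graph, and we take all widths to be at least 2. A decomposition of width $O(\mathrm{tw})$ can be found in time $2^{O(\mathrm{tw})}n$ [Kor21], so we assume that one is given. As in [KLP17], we will need to balance it.

**Theorem 2** [BH98]**.** *There is a constant $c_0$ such that a tree decomposition of width $w$ of an $n$-vertex graph can be turned in polynomial time into a rooted binary one of width at most $3w+2$ and height at most $c_0\log_2 n$.*

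## 3 Games as labeling problems

We first isolate the properties of games that the algorithms use.

**Labeling systems:** A *system* on a set $V$ gives each vertex $u\in V$ a set $S_u\subseteq V$ and a function $f_u:\mathbb R^{S_u}\to\mathbb R$. We require that $f_u$ is monotone, satisfies $f_u(x+c)=f_u(x)+c$, and can be evaluated in polynomial time on rational vectors. The system is *explicit* if each $f_u$ is given as a maximum or a minimum of at most $|S_u|$ affine functions. A tree decomposition of the system is a tree decomposition of the graph in which every set $\{u\}\cup S_u$ is a clique. We *assign* each $u$ to one node whose bag contains this set.

A labeling $x\in\mathbb R^V$ *satisfies* $u$ if $x(u)\ge f_u(x)$. It is *valid* if it satisfies every vertex, and *refuting* if it satisfies none. It is *$L$-bounded* if its entries are integers in $[0,2^L)$.

In the problem **Labeling** we are given a system, a tree decomposition of width $w$, and $L$ in unary. We must accept if there is an $L$-bounded valid labeling, and reject if there is an $L$-bounded refuting one. Otherwise either answer is allowed.

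For $X\subseteq V$, $x\in\mathbb R^X$ and $u\in X$, define the *sector*
$$\mathrm{Sec}(x,u)=\{y\in\mathbb R^X:\ y(v)-y(u)\ge x(v)-x(u)\text{ for all }v\in X\}.$$
Thus $y\in\mathrm{Sec}(x,u)$ means that $y-x$ attains its minimum at $u$.

**Lemma 3.** *(a) If $\{u\}\cup S_u\subseteq X$ and $x$ does not satisfy $u$, then no $y\in\mathrm{Sec}(x,u)$ satisfies $u$.*

*(b) Let $K\subseteq\mathbb Z^X$ be closed under coordinatewise minimum and under adding integer constants. If $x\in\mathbb Z^X$ and $K$ meets $\mathrm{Sec}(x,u)$ for every $u\in X$, then $x\in K$.*

*Proof.* (a) Let $c=y(u)-x(u)$. Then $y\ge x+c$, so $f_u(y)\ge f_u(x)+c>x(u)+c=y(u)$.

(b) For each $u$ take $y^u\in K\cap\mathrm{Sec}(x,u)$, shifted so that $y^u(u)=x(u)$. Then $y^u\ge x$, and the minimum of these vectors is $x$. ∎

Every $y$ lies in some sector of $x$. By (a), no system has both a valid and a refuting labeling.

**Lemma 4.** *Given a discounted game of treewidth $\mathrm{tw}$, a vertex $s$ and an integer $j$, we can approximate $\mathrm{val}(s)$ within $2^{-j}$ in time $(N+j)^{O(1)}$ using an oracle for Labeling on explicit systems of width $O(\mathrm{tw})$.*

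*Proof.* Take a rooted binary decomposition of $G$ with bags $B_t$ and $\nu$ nodes. Let $R$ be the largest absolute value of a reward, and put
$$\kappa=\left\lceil\frac{\nu+1}{1-\beta}\right\rceil,\qquad \Gamma=2^j(\kappa+1),\qquad \Theta=\left\lceil\frac{\Gamma R}{1-\beta}\right\rceil+\kappa+1 .$$
For each integer $\theta\in[-\Theta,\Theta]$ we build a system. It contains the vertices of $G$, a new vertex $z$ that plays the role of zero, and auxiliary vertices that spread each $\mathrm{op}_u$ over the decomposition.

For an arc $(u,v)$ let $g_{uv}(x)=\Gamma r(u,v)+\beta x(v)+(1-\beta)x(z)$, and place the arc at a node containing both its ends. For $u\in B_t$, let $A(u,t)$ be the set of arcs leaving $u$ that are placed at $t$ or below. If it is nonempty, create a vertex $[u,t]$.

The function $f_{[u,t]}$ applies $\mathrm{op}_u$ to the following terms: $g_{uv}(x)$ for the arcs $(u,v)$ placed at $t$, and $x([u,t'])$ for the children $t'$ of $t$ for which $[u,t']$ exists. If $u$ is random, each term is weighted in proportion to the total probability of the arcs it represents. Finally, set $f_u(x)=x([u,t_u])$, where $t_u$ is the highest node containing $u$, and $f_z(x)=x(s)-\theta$.

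This system is explicit. To obtain a decomposition of width $O(\mathrm{tw})$, add to each $B_t$ the vertex $z$ and all $[u,t']$ with $u\in B_t$ and $t'$ equal to $t$ or a child of $t$.

Let $F^\Gamma$ be the Bellman operator for the rewards $\Gamma r$. Its fixed point is $\Gamma\,\mathrm{val}$. Suppose that $x(z)=0$ and that each auxiliary label is within 1 of the value of its function. Induction up the tree then gives
$$|f_u(x)-F^\Gamma_u(x)|\le\nu\qquad\text{for all }u\in V(G).$$
We use this twice, with $x(z)=0$ in both cases.

- Suppose that $\Gamma\,\mathrm{val}(s)\le\theta-\kappa$. Set $x(u)=\lceil\Gamma\,\mathrm{val}(u)\rceil+\kappa$, and set $x([u,t])=\lceil f_{[u,t]}(x)\rceil$ bottom-up. Then
$$f_u(x)\le\Gamma\,\mathrm{val}(u)+\beta(\kappa+1)+\nu\le\Gamma\,\mathrm{val}(u)+\kappa\le x(u).$$
Also $f_z(x)\le0$, so $x$ is valid.
- Suppose that $\Gamma\,\mathrm{val}(s)\ge\theta+\kappa+1$. Set $x(u)=\lfloor\Gamma\,\mathrm{val}(u)\rfloor-\kappa$, and set $x([u,t])=\lceil f_{[u,t]}(x)\rceil-1$ bottom-up. Then
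$$f_u(x)\ge\Gamma\,\mathrm{val}(u)-\beta(\kappa+1)-\nu>\Gamma\,\mathrm{val}(u)-\kappa\ge x(u).$$
Also $f_z(x)>0$, so $x$ is refuting.

All these labels have absolute value at most $\Theta+\nu$. After a shift, both labelings are $L$-bounded for some $L=(N+j)^{O(1)}$.

The oracle therefore accepts $\theta=\Theta$ and rejects $\theta=-\Theta$. Bisection finds a $\theta$ that is accepted while $\theta-1$ is rejected. By the two cases above, $|\Gamma\,\mathrm{val}(s)-\theta|<\kappa+1$. We output $\theta/\Gamma$. ∎

From now on, $n$ and $N$ refer to the Labeling instance, except in statements about games.

## 4 Treewidth: rounded dynamic programming

A table storing all labels of a bag would have $2^{\Theta(Lw)}$ entries. Instead, for each two vertices of the bag we store only an interval containing the difference of their labels. If a valid labeling exists, this rounded table always has a solution, but it may also have spurious ones. We show that each spurious solution reveals something about a refuting labeling.

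**Grids and cells:** Order $V$, and call $(a,b)$ with $a<b$ a *pair*. The *difference* of $x$ on this pair is $x(a)-x(b)$. All differences of an $L$-bounded labeling lie in $J=\{-2^L,\dots,2^L-1\}$.

A *grid* gives every pair a partition of $J$ into intervals. We start from the grid with the single interval $J$ for each pair, and refine it by halving intervals. Put $\rho=n^2(L+1)$. For a fixed $L$-bounded labeling, the following can happen fewer than $\rho$ times:

> (∗) For some pair, the interval containing the difference of the labeling is halved.

For $X\subseteq V$, consider the vectors of $\mathbb Z^X$ whose differences all lie in $J$. Two of them are in the same *cell* if, on every pair in $X$, their differences lie in the same interval.

**Lemma 5.** *If $|X|\le D$ and every pair has at most $q$ intervals, there are at most $(D^2q)^D$ cells. They can be listed, with one representative each, in time $(Dq)^{O(D)}L^{O(1)}$.*

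*Proof.* Distinct cells are separated by one of fewer than $D^2q$ hyperplanes of the form $y(a)-y(b)=i+\frac12$. An arrangement of $h$ hyperplanes in dimension at most $D$ has at most $(h+1)^D$ regions.

To list the cells, choose intervals one pair at a time, constraining the remaining pairs to $J$. Use Bellman–Ford to discard infeasible choices and to find integer representatives. Every surviving partial choice extends to a cell, so the same bound holds at each stage. ∎

**Rounded labelings:** A *rounded labeling* selects one interval of the grid for each pair that shares a bag. We require that every bag $B_t$ has a *witness* $y^t\in\mathbb R^{B_t}$. This is a vector that satisfies the vertices assigned to $t$ and whose differences lie in the convex hulls of the selected intervals. Witnesses of different bags need not agree.

**Lemma 6.** *Let $x$ be an $L$-bounded refuting labeling. Every rounded labeling selects, for some pair, an interval that has at least two elements and contains the difference of $x$.*

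*Proof.* Suppose not, and consider a pair $(a,b)$ sharing a bag. Its selected interval is a singleton, or lies entirely on one side of $x(a)-x(b)$. In both cases the sign of $(y^t-x)(a)-(y^t-x)(b)$ is the same for all bags $B_t$ containing the pair.

It follows that there is a function $\varphi:V\to\mathbb R$ which orders every bag $B_t$, ties included, as $y^t-x$ does. Indeed, process the bags from the root down. The vertices of $B_t$ that already have a value lie in the parent bag, so they are ordered correctly. The new vertices can be inserted among them at the required positions.

Let $u$ minimize $\varphi$, and let $t$ be the node to which $u$ is assigned. Then $y^t\in\mathrm{Sec}(x|_{B_t},u)$. Since $x$ does not satisfy $u$, Lemma 3(a) shows that $y^t$ does not either. This contradicts the definition of a witness. ∎

**Theorem 7.** *Labeling for explicit systems can be solved in time $N^{O(w)}$. Hence all the games of Section 2 can be solved in time $N^{O(\mathrm{tw})}$.*

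*Proof.* Repeat the following $\rho$ times. If there is no rounded labeling, reject. Otherwise find one, and halve every non-singleton interval that it selects. If all repetitions are completed, accept.

An $L$-bounded valid labeling induces a rounded labeling for every grid, so in its presence we accept. If there is an $L$-bounded refuting labeling, then by Lemma 6 every completed repetition causes (∗) for it, so we reject.

It remains to find rounded labelings. Each pair has at most $\rho+1$ intervals. Difference constraints with integer bounds have an integer solution whenever they have a real one, so the possible selections on a bag are among its cells. By Lemma 5 there are $N^{O(w)}$ of these.

At most $w+1$ vertices are assigned to a bag. To test whether a cell has a witness, we guess which term attains each minimum and solve a linear program, for at most $(w+1)^{w+1}$ guesses. Working bottom-up, we keep a cell if it has a witness and every child has a kept cell selecting the same intervals on the common pairs. A rounded labeling exists exactly when a cell is kept at the root, and it can be read off the tables.

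The statement about games follows from Theorem 1 and Lemma 4. ∎

## 5 Treewidth revisited: an FPT algorithm

The tables of Section 4 are too large because each pair has polynomially many intervals. As in [KLP17], we would like only polylogarithmically many. We keep the grid and now call its intervals *atoms*. Each node of the decomposition will perform a binary search through the atoms, so that it only ever distinguishes a few unions of atoms.

The price is that a node must call its children recursively, and the numbers of calls multiply along a branch. Two facts keep this product polynomial. First, a node makes a number of calls that is a fixed polynomial in its bag size and in the logarithm of the number of atoms. Second, we can merge $\Omega(\log\log N)$ consecutive levels of a balanced decomposition and still afford the table of a merged bag.

### 5.1 Searching one bag

**Lemma 8.** *Given a finite nonempty $Y\subseteq\mathbb Z^X$, we can find in polynomial time an $x\in\mathbb Z^X$ such that every sector of $x$ contains at least $|Y|/|X|$ points of $Y$.*

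*Proof.* Consider
$$\Phi(x)=|X|\sum_{y\in Y}\max_{v\in X}\big(x(v)-y(v)\big)-|Y|\sum_{v\in X}x(v).$$
This function is invariant under adding constants. It is bounded below, because a maximum is at least an average.

Fix one coordinate of $x$ to 0, and replace each maximum by a variable $h_y$ with constraints $h_y-x(v)\ge-y(v)$. The resulting linear program is totally unimodular, so we can compute an integer minimizer $x$ of $\Phi$.

Increase $x(u)$ by 1. By integrality, the maximum for $y$ increases by 1 if $y\in\mathrm{Sec}(x,u)$, and is unchanged otherwise. So $\Phi$ changes by $|X|\cdot|Y\cap\mathrm{Sec}(x,u)|-|Y|$, which must be nonnegative. ∎

If all differences of the points of $Y$ lie in $J$, so do those of $x$. This is because $\mathrm{Sec}(x,a)$ and $\mathrm{Sec}(x,b)$ both meet $Y$ for every pair $(a,b)$.

**Lemma 9.** *Let $|X|\le D$ with $D\ge2$, and suppose that each pair has at most $2^\Lambda$ atoms, where $\Lambda\ge1$ is an integer. There is an algorithm that repeatedly proposes a vector $x\in\mathbb Z^X$, receives an arbitrary answer $u\in X$ to each proposal, and has the following properties.*

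*(i) It stops after at most $Q=D^5\Lambda^2$ proposals. It marks at most $Q$ atoms per pair, none of them a singleton.*

*(ii) Let $y\in\mathbb Z^X$ have all differences in $J$. Then $y\in\mathrm{Sec}(x,u)$ for some proposal $x$ with answer $u$, or some difference of $y$ lies in a marked atom of the corresponding pair.*

*(iii) It runs in time $(D\Lambda)^{O(D)}(2^\Lambda L)^{O(1)}$, and its proposals have $O(L)$-bit entries.*

*Proof.* A *block* is a union of consecutive atoms. We maintain a private grid of blocks, initially with the single block $J$ for each pair, and run $D^2\Lambda$ phases.

A phase begins by listing the cells of the private grid. Let $Y$ contain one representative of each. While $Y\neq\emptyset$, we propose the vector $x$ of Lemma 8, receive $u$, and delete $Y\cap\mathrm{Sec}(x,u)$ from $Y$. For every pair, we say that the block containing the difference of $x$ is *touched*.

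At the end of the phase, we split each touched block with two or more atoms into two blocks whose numbers of atoms differ by at most one. If a touched block is a single atom with at least two elements, we mark it.

(i) A phase starts with $|Y|\le2^{\Lambda D^2}$, and every proposal deletes at least a $1/D$ fraction of $Y$. So a phase has at most $D^3\Lambda$ proposals. Each proposal touches one block per pair.

(ii) Suppose that $y$ lies in none of the answered sectors. Fix a phase, and let $y'$ represent the cell of $y$. At some point $y'$ is deleted by a proposal $x$ with answer $u$. Since $y'\in\mathrm{Sec}(x,u)$ and $y\notin\mathrm{Sec}(x,u)$, some $v$ satisfies
$$y(v)-y(u)<x(v)-x(u)\le y'(v)-y'(u).$$
On the pair formed by $u$ and $v$, one block contains the differences of both $y$ and $y'$. By the inequality, this block has at least two elements and is touched. It is therefore split or marked.

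For each pair, the block containing the difference of $y$ can be split at most $\Lambda$ times. This accounts for at most $\binom D2\Lambda<D^2\Lambda$ phases, so in some phase such a block is marked.

(iii) Each pair has at most $Q+1$ blocks at all times, so Lemmas 5 and 8 give the time bound. Each proposal has a zero coordinate and all its differences in $J$. ∎

### 5.2 The recursive algorithm

**Construction:** Let $C$ be a sufficiently large absolute constant, and put
$$\Lambda=\lceil C\log_2N\rceil,\qquad m=\max\{3w+4,\ \lceil\Lambda^{1/4}\rceil\},\qquad D=m^2 .$$
Apply Theorem 2, and add one fixed vertex $z$ to every bag. Cut the tree into subtrees of $h=\lfloor\log_2m\rfloor$ consecutive levels, and merge each subtree into one node whose bag is the union of its bags.

In the new decomposition, each bag $X_t$ has size at most $D$, each node has at most $m$ children, and the height is at most $c_0\log_2 n/h$. We assign every vertex to a node of this decomposition. Let $\partial t$ be the intersection of $X_t$ with the parent bag, and let $\partial t=\{z\}$ at the root.

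Let $V_t$ be the union of the bags in the subtree of $t$. Consider the integer labelings of $V_t$ that satisfy all vertices assigned to this subtree, and let $K_t\subseteq\mathbb Z^{\partial t}$ be the set of their restrictions to $\partial t$.

The set $K_t$ is closed under adding integer constants. It is also closed under coordinatewise minimum. Indeed, if $x$ and $y$ satisfy $u$ and $x(u)\le y(u)$, then $\min(x,y)(u)=x(u)\ge f_u(x)\ge f_u(\min(x,y))$.

**The procedure Test:** For $x_0\in\mathbb Z^{\partial t}$ and $u_0\in\partial t$, the call $\mathrm{Test}(t,x_0,u_0)$ tries to show that $K_t$ meets $\mathrm{Sec}(x_0,u_0)$. It runs the algorithm of Lemma 9 on $X_t$, and treats each proposal $x$ as follows.

1. If $x(v)-x(u_0)<x_0(v)-x_0(u_0)$ for some $v\in\partial t$, answer $v$.
2. Otherwise, if $x$ does not satisfy some vertex $u$ assigned to $t$, answer $u$.
3. Otherwise, call $\mathrm{Test}(t',x|_{\partial t'},u)$ for every child $t'$ and every $u\in\partial t'$. If one of these calls rejects, answer its $u$.
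4. If all these calls accept, abandon the search and accept.

If the search stops by itself, the call rejects. All calls use the same atoms, and their marks are collected in a common list.

**Lemma 10.** *If $\mathrm{Test}(t,x_0,u_0)$ accepts, then $K_t$ meets $\mathrm{Sec}(x_0,u_0)$.*

*Proof.* We use induction on the height of $t$. Let $x$ be the last proposal. For each child $t'$, the induction hypothesis shows that $K_{t'}$ meets every sector of $x|_{\partial t'}$. By Lemma 3(b), $x|_{\partial t'}\in K_{t'}$.

The sets $V_{t'}\setminus\partial t'$ are disjoint from each other and from $X_t$. Hence $x$ extends to a labeling of $V_t$ that satisfies all vertices assigned below $t$. Since rule 2 did not apply, it also satisfies those assigned to $t$, so $x|_{\partial t}\in K_t$. Since rule 1 did not apply, $x|_{\partial t}\in\mathrm{Sec}(x_0,u_0)$. ∎

**Lemma 11.** *Let $y$ be an $L$-bounded valid labeling with $y|_{\partial t}\in\mathrm{Sec}(x_0,u_0)$. If $\mathrm{Test}(t,x_0,u_0)$ rejects, then some difference of $y$ lies in an atom marked by this call or by one of its recursive calls.*

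*Proof.* We again use induction. By Lemma 9(ii), either we are done, or $y|_{X_t}\in\mathrm{Sec}(x,u)$ for some proposal $x$ with answer $u$. Consider the rule that gave this answer.

Rule 1 would give $y(u)-y(u_0)\le x(u)-x(u_0)<x_0(u)-x_0(u_0)$, contrary to the assumption on $y$. Rule 2 would contradict the validity of $y$, by Lemma 3(a).

So some call $\mathrm{Test}(t',x|_{\partial t'},u)$ rejected. We have $y|_{\partial t'}\in\mathrm{Sec}(x|_{\partial t'},u)$, and the induction hypothesis applies. ∎

**Theorem 12.** *Labeling can be solved deterministically in time $2^{O(w^2\log w)}N^{O(1)}$.*

*Proof.* Start with the single atom $J$ for each pair, and run up to $\rho$ rounds. In each round, call $\mathrm{Test}(\mathrm{root},0,z)$. If it accepts, accept. Otherwise halve all marked atoms and clear the marks. If every round rejects, reject.

*Correctness.* If we accept, Lemma 10 gives a valid labeling, so no refuting labeling exists. Conversely, let $y$ be an $L$-bounded valid labeling. The sector at the root is all of $\mathbb R^{\{z\}}$. By Lemma 11, every rejecting round causes (∗) for $y$, so some round accepts.

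*Number of calls.* Suppose that each pair has at most $2^\Lambda$ atoms at the start of a round. Since $\Lambda\le m^4$ and $D=m^2$, we have $Q\le m^{18}$. A call therefore makes at most $Q\cdot m\cdot D\le m^{21}$ direct recursive calls. As $\log_2m\le2h$, the total number of calls in the round is at most
$$2\,m^{21c_0\log_2n/h}\le 2\,n^{42c_0}.$$
This bound does not depend on $w$, $L$ or $C$.

*Number of atoms.* Each call marks at most $m^{18}$ atoms per pair. As long as the supposition above holds, a pair therefore never has more than
$$1+2\rho\,m^{18}n^{42c_0}$$
atoms. We have $n,L,w\le N$ and $m\le3N+4+\Lambda$. So the binary logarithm of this quantity is at most $c_1(\log_2N+\log_2\Lambda)$, for a constant $c_1$ independent of $C$. This is at most $\Lambda$ once $C$ is large enough. By induction, the supposition holds in every round.

*Time per call.* Apart from its recursive calls, a call takes time $(D\Lambda)^{O(D)}N^{O(1)}=m^{O(m^2)}N^{O(1)}$. If $m=3w+4$, then $m^{O(m^2)}=2^{O(w^2\log w)}$. Otherwise $m=O(\log^{1/4}N)$, and $m^{O(m^2)}=N^{O(1)}$. Multiplying by the numbers of calls and rounds gives the claimed bound. ∎

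Combining this with Theorem 1 and Lemma 4, we obtain the main result.

**Theorem 13.** *Parity, mean-payoff, discounted, simple stochastic and stochastic mean-payoff games can be solved deterministically in time $2^{O(\mathrm{tw}^2\log\mathrm{tw})}N^{O(1)}$.*

Theorem 12 does not need the system to be explicit, so it also applies when the players move simultaneously. In a *concurrent discounted game*, the players choose actions $a,b$ at a vertex $u$. They receive reward $r(u,a,b)$ and move to $v$ with probability $p(v\mid u,a,b)$. The value vector is the unique fixed point of the operator whose coordinate $u$ is the value of the matrix game with entries $r(u,a,b)+\beta\sum_vp(v\mid u,a,b)x(v)$ [Sha53].

**Corollary 14.** *Let $w$ be the treewidth of the graph in which each vertex of a concurrent discounted game forms a clique with its possible successors. The values can be approximated within $2^{-j}$ in time $2^{O(w^2\log w)}(N+j)^{O(1)}$.*

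*Proof.* Repeat the proof of Lemma 4 without auxiliary vertices and with $\nu=0$. Let $f_u(x)$ be the value of the matrix game with entries
$$\Gamma r(u,a,b)+\beta\sum_vp(v\mid u,a,b)x(v)+(1-\beta)x(z).$$
This function is monotone, commutes with adding constants, and can be evaluated by linear programming. Adding $z$ increases the width by one. Now apply Theorem 12. ∎

## 6 Clique-width

We finish by reducing clique-width to treewidth. Following [KLP17], we route the arcs of each biclique through new representative vertices. In a game these vertices need owners, so we keep separate representatives for the two players.

A *directed clique-width expression* with $\mathrm{cw}$ labels builds a digraph from single labeled vertices using three operations: disjoint union, renaming a label, and the join $\eta(a,b)$. The join adds all arcs from vertices labeled $a$ to vertices labeled $b$.

**Construction:** Let $G$ be a mean-payoff game, given by such an expression, in which the reward of an arc depends only on its tail. We build a game $G'$ that contains $V(G)$. For every node $t$ of the expression, every label $a$ used at $t$, and each player $P$, add vertices $\mathrm{up}(t,a,P)$ and $\mathrm{down}(t,a,P)$ owned by $P$. The arcs of $G'$ are as follows.

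- If a leaf $t$ introduces $v$ with label $a$, add $v\to\mathrm{up}(t,a,P)$ for the owner $P$ of $v$, carrying the reward of $v$. Also add $\mathrm{down}(t,a,P)\to v$ for both players.
- If label $a$ at a child $t'$ becomes label $a'$ at its parent $t$ (possibly $a'=a$), add $\mathrm{up}(t',a,P)\to\mathrm{up}(t,a',P)$ and $\mathrm{down}(t,a',P)\to\mathrm{down}(t',a,P)$ for both players.
- If $t$ is a join $\eta(a,b)$ and both labels are used, add $\mathrm{up}(t,a,P)\to\mathrm{down}(t,b,P)$ for both players.

All other rewards are 0. We then delete the new vertices from which no vertex of $G$ is reachable.

**Theorem 15.** *Given an expression with $\mathrm{cw}$ labels, we can find in time $2^{O(\mathrm{cw}^2\log\mathrm{cw})}N^{O(1)}$ the winning regions of a parity game, or the vertices of nonnegative value in a mean-payoff game whose rewards depend only on tails.*

*Proof.* By Theorem 1(c), it suffices to treat the second case. Give each node of the expression a bag containing the new vertices of that node and of its children, and at a leaf also the introduced vertex. This is a tree decomposition of $G'$ of width at most $12\,\mathrm{cw}$.

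The new vertices induce an acyclic graph. For $u,v\in V(G)$, there is a path from $u$ to $v$ through new vertices exactly when $(u,v)$ is an arc of $G$. All internal vertices of such a path belong to the owner of $u$, and its total reward is that of $u$. So each player can imitate in $G'$ any strategy for $G$, with every move taking at most $|V(G')|$ steps.

Mean-payoff games have optimal positional strategies [EM79]. If $v$ has nonnegative value in $G$, Max can keep the accumulated reward bounded from below. If its value is negative, Min can make the accumulated reward decrease at a linear rate. Both guarantees survive the imitation. Hence $v$ has nonnegative value in $G$ if and only if it does in $G'$, and we apply Theorem 13. ∎

## 7 Conclusion

We have shown that rounding labels in a tree decomposition can solve infinite games exactly, provided that one rounds differences and learns the grid. This gives:

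- An $N^{O(\mathrm{tw})}$ dynamic program for parity, mean-payoff, discounted and turn-based stochastic games.
- A $2^{O(\mathrm{tw}^2\log\mathrm{tw})}N^{O(1)}$ algorithm for the same games, which also approximates concurrent discounted games to any number of bits.
- An FPT algorithm by clique-width for parity games and for mean-payoff games with rewards on vertices.

The exponent of $N$ in the FPT algorithm is a large constant that we have not tried to reduce. It would be interesting to obtain a near-linear dependence on $n$, or a single-exponential dependence on the treewidth. Our proofs rely on undirected separators, so they leave open the corresponding questions for directed measures such as DAG-width.
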